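\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\ge{\geqslant}
\def\le{\leqslant}
\def\a{\alpha}
\def\e{\epsilon}
\def\s{\sigma}
\def\i{^{-1}}
\def\<{\langle}
\def\>{\rangle}
\def\FF{\mathbb F}
\def\AA{\mathbb A}
\def\PP{\mathbb P}
\def\WW{\mathbb W}
\def\kk{\Bbbk}
\def\co{\mathcal O}
\def\ca{\mathcal A}
\def\ch{\mathcal H}
\def\fo{\mathfrak o}
\def\fm{\mathfrak m}
\def\fp{\mathfrak p}
\def\fq{\mathfrak q}
\def\tW{\tilde W}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\defect}{def}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gr}{Gr}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem*{rmk*}{Remark}

\begin{document}

\title[]{Singularities of Newton strata and affine Deligne-Lusztig varieties}
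\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the affine Deligne-Lusztig varieties $X_\mu(b)$ of an unramified group are Cohen-Macaulay as perfect schemes, and that their shifted constant sheaves are perverse. The same holds for $X_w(b)$ with $w$ cordial, and for all closed Newton strata of Hodge type Shimura varieties with good reduction. For arbitrary $w$, the depth of $X_w(b)$ differs from its dimension by at most half the number of positive roots. On the other hand, every projective variety over a finite field occurs as an intersection of irreducible components of some $X_\mu(1)$.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection{} Let $F$ be a non-archimedean local field of any characteristic, with uniformizer $\e$ and residue field $\FF_q$ of characteristic $p$. Let $L$ be the completed maximal unramified extension of $F$, with valuation ring $\fo$, residue field $\kk$ and Frobenius $\s$. Let $G$ be a connected reductive group over $\co_F$, let $K=G(\fo)$, and let $I \subset K$ be a $\s$-stable Iwahori subgroup.

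For $b \in G(L)$, a dominant coweight $\mu$ and an element $w$ of the extended affine Weyl group $\tW$, the affine Deligne-Lusztig varieties are
$$X_\mu(b)=\{gK;\ g\i b \s(g) \in K \e^\mu K\}, \qquad X_w(b)=\{gI;\ g\i b \s(g) \in I \dot w I\}.$$
Replacing $K\e^\mu K$ by its closure gives $X_{\le \mu}(b)$. We regard all of them as perfect schemes over $\kk$. In mixed characteristic this is the structure provided by \cite{Zh} and \cite{BS}.

\subsection{} In \cite{He1}, He related the nonemptiness of $X_w(1)$ to the closure of a Steinberg fiber in the wonderful compactification. Much has since been learned about global invariants. See \cite{GHN1} for nonemptiness in the basic case, \cite{GHKR}, \cite{Vi1}, \cite{Ha1}, \cite{Zh} and \cite{He2} for dimensions, \cite{HV2}, \cite{Ta} and \cite{MV} for equidimensionality, and \cite{ZZ} and \cite{Ni} for irreducible components.

The singularities are far less understood. To our knowledge they have been studied only where an explicit description of the variety is available, as in \cite{Vo}, \cite{GHN2} and \cite{FI}. The comparison with Steinberg fibers suggests what to expect. A Steinberg fiber of a simply connected group is cut out by the fundamental characters, and is therefore a complete intersection \cite{St}. For $\s$-conjugation there are no such invariant functions, and the literal analogue is false: a reduced Newton stratum need not even be Cohen-Macaulay (\S\ref{mac}).

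\subsection{} We show that after perfection the analogy does hold, at the level of local cohomology. Call a perfect variety $X$ a {\it cohomological complete intersection} if it is equidimensional, its local rings are Cohen-Macaulay, and $\FF_\ell[\dim X]$ is perverse for every prime $\ell \neq p$.

\begin{thm*}
The following are cohomological complete intersections:

(1) every $X_\mu(b)$;

(2) every $X_w(b)$ with $w$ cordial in the sense of \cite{MV};

(3) the perfection of every closed Newton stratum of a Shimura variety of Hodge type with hyperspecial level at $p>2$, and of the Siegel modular variety for any $p$. This includes the supersingular locus.
\end{thm*}

The known equidimensionality theorems are the part of this statement that concerns generic points. One new consequence is that every connected component of these varieties is connected in codimension one. Another is that the supersingular locus satisfies the weak Lefschetz theorem. In equal characteristic $X_{\le \mu}(b)$ is Cohen-Macaulay as well.

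For general $w$, the variety $X_w(b)$ need not be equidimensional \cite[Section 5]{GH}. We prove that its depth is nevertheless at least $\dim X_w(b)-\frac12 l(w_0)$, where $w_0$ is the longest element of the finite Weyl group. The precise statements are Theorems \ref{main1} and \ref{main2} and Corollaries \ref{shimura} and \ref{conn}.

These results concern the variety as a whole, and the way its components meet can be arbitrarily complicated. Theorem \ref{univ} says that every projective variety over $\FF_q$ is, up to perfection, an intersection of irreducible components of some $X_\mu(1)$ with $\mu$ minuscule.

\subsection{} The substitute for the fundamental characters is purity, in the strong form that a Newton point can only jump along a closed subset with affine complement. Such a subset need not be given by one equation, but it lowers the depth of a {\it perfect} variety by at most one.

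Purity goes back to de Jong and Oort \cite{dJO}, and its affine form to Vasiu \cite{Va}. The version we use is due to Viehmann \cite{Vi2} for split groups in equal characteristic, and to Li and Vasiu \cite{LV} for $F$-crystals. The use of affine stratifications to bound cohomological dimension is classical \cite{RV}. Its relation to the depth of a perfection rests on a theorem of Lyubeznik \cite{Ly}; see also \cite{BBLSZ} and \cite{CL}. The comparison of Newton strata with affine Deligne-Lusztig varieties in \cite{HV2}, \cite{MV} and \cite{Ta} uses finite correspondences, which preserve dimension but not depth in general. We compare strict henselizations instead.

\subsection{} Section 1 contains the definition of depth and two lemmas about it. In section 2 we prove purity over perfect bases and bound the depth of Newton strata in any family. In section 3 we pass from Newton strata to affine Deligne-Lusztig varieties. The main results are deduced in section 4. In section 5 we show that perfection is necessary, and study intersections of components.

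\section{Depth of perfect varieties}

\subsection{} Unless otherwise stated, schemes are perfect. A {\it variety} is a separated $\kk$-scheme which is locally the perfection of a scheme of finite type. A morphism is {\it smooth} if it is locally the perfection of a smooth morphism. For a point $x$ of a variety, $d(x)$ is the dimension of the closure of $x$.

Let $\ca$ be either the structure sheaf $\co$ or a constant sheaf $\FF_\ell$ with $\ell \neq p$. For a point $x$ of a scheme $X$, let $H^i_x(X, \ca)$ be the \'etale cohomology of $\Spec \co^{sh}_{X, x}$ with support in the closed point. For a variety $X$, set
$$\depth_\ca X=\inf\{i+d(x);\ x \in X,\ H^i_x(X, \ca) \neq 0\}, \qquad \depth X=\min_\ca \depth_\ca X.$$
Depth can be computed \'etale locally. Taking generic points and $i=0$, we see that every irreducible component has dimension at least $\depth_\ca X$.

Following \cite{CL}, $X$ is {\it Cohen-Macaulay} if $H^i_x(X, \co)=0$ for all $x$ and all $i<\dim \co_{X, x}$. So $\depth_\co X=\dim X$ if and only if $X$ is equidimensional and Cohen-Macaulay.

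\subsection{}\label{dep} We will use the following facts.

(1) $\depth_{\FF_\ell} X \ge e$ if and only if $\FF_\ell[e] \in {}^pD^{\ge 0}(X)$. This is the definition of the perverse $t$-structure \cite{BBD}. In particular, a nonempty $X$ is a cohomological complete intersection if and only if $\depth X=\dim X$.

(2) Let $X$ be the perfection of a closed subscheme of the ordinary affine space $\AA^N$. Then $\depth_\co X \ge e$ if and only if the local cohomology sheaves $\ch^m_X(\co_{\AA^N})$ vanish for $m>N-e$.

Indeed, let $(A, \fm)$ be a regular local ring of characteristic $p$ and dimension $n$, and let $\mathfrak a$ be an ideal. By \cite[Theorem 1.1]{Ly}, $H^{n-i}_{\mathfrak a}(A)=0$ if and only if Frobenius is nilpotent on $H^i_\fm(A/\mathfrak a)$. By \cite[\S 2.5]{CL}, this means that $H^i_\fm$ of the perfection of $A/\mathfrak a$ vanishes. Apply this to the local ring of $\AA^N$ at $x$, which has dimension $N-d(x)$.

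(3) If $X' \to X$ is smooth and surjective of relative dimension $r$, then $\depth_\ca X'=\depth_\ca X+r$. It suffices to consider $X'=X \times \AA^r$, and this case follows from (1) and (2). Also, a smooth variety of pure dimension $d$ has depth $d$.

\begin{lem}\label{aff}
Let $Z$ be a closed subset of a variety $X$ such that $j: X-Z \to X$ is an affine morphism. Then $\depth_\ca Z \ge \depth_\ca X-1$.
\end{lem}

Let $\depth_\ca X \ge e$. If $\ca=\FF_\ell$, then $j_!$ is $t$-exact by \cite[4.1.3]{BBD}. The outer terms of the triangle
$$\FF_{\ell, X}[e-1] \to \FF_{\ell, Z}[e-1] \to j_! \FF_\ell[e] \to$$
lie in ${}^pD^{\ge 0}$, hence so does the middle term.

If $\ca=\co$, we may assume that $X$ is as in \ref{dep} (2). Then $U=X-Z$ is affine and closed in $\AA^N-Z$. On $\AA^N-Z$, each $\ch^m_X(\co)$ is a union of coherent sheaves on thickenings of $U$, so it has no higher cohomology. Therefore $H^m_U(\AA^N-Z, \co)=H^0(\AA^N-Z, \ch^m_X(\co))$, and this vanishes for $m>N-e$. The exact sequence
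$$H^{m-1}_U(\AA^N-Z, \co) \to H^m_Z(\AA^N, \co) \to H^m_X(\AA^N, \co)$$
gives $H^m_Z(\AA^N, \co)=0$ for $m>N-e+1$. \qed

\begin{lem}\label{lim}
Let $T=\varprojlim T_n$, where the $T_n$ are varieties and the maps $T_{n+1} \to T_n$ are affine, smooth and surjective with geometrically irreducible fibers. Let $t_0 \in T_0$ and let $t$ be the generic point of the fiber of $T$ over $t_0$. Then $\dim \co_{T, t}=\dim \co_{T_0, t_0}$. Moreover, $H^i_t(T, \ca) \neq 0$ if and only if $H^i_{t_0}(T_0, \ca) \neq 0$.
\end{lem}

Let $t_n$ be the image of $t$ in $T_n$. All the rings $\co_{T_n, t_n}$ have the same dimension. A chain of primes in their direct limit $\co_{T, t}$ stays strict at some finite level, and chains lift to the limit by flatness. This proves the first statement.

The map $\co^{sh}_{T_0, t_0} \to \co^{sh}_{T, t}$ is faithfully flat, and the preimage of the closed point is the closed point. So $H^i_t(T, \co)$ is the base change of $H^i_{t_0}(T_0, \co)$ along this map. For $\FF_\ell$, smooth base change gives $H^i_{t_0}(T_0, \FF_\ell) \cong H^i_{t_n}(T_n, \FF_\ell)$ for all $n$, and we pass to the limit. \qed

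\section{Purity and the depth of Newton strata}

\subsection{} For a perfect $\kk$-algebra $R$, let $\WW(R)$ be $R[[\e]]$ if $F$ has characteristic $p$, and $W(R) \otimes_{W(\FF_q)} \co_F$ otherwise. Set $LG(R)=G(\WW(R)[\e\i])$. Every $v \in \WW(R)^n$ has a unique expansion $\sum_{i \ge 0} [v_i] \e^i$ with $v_i \in R^n$. We call the coordinates of the $v_i$ the {\it digits} of $v$.

Let $(\a_i)$ be the simple roots, $(\omega_i)$ the fundamental weights in their rational span, and $\rho$ the half sum of the positive roots. Let $B(G)$ be the set of $\s$-conjugacy classes $[b]$ of $G(L)$, with its usual partial order. We write $\nu_b$ for the dominant Newton point and $J_b$ for the $\s$-centralizer, and set $\defect(b)=\mathrm{rank}_F G-\mathrm{rank}_F J_b$.

An element $g \in LG(S)$ gives a class $[b_s]$ at each point $s \in S$. The set $S_{\le b}=\{s;\ [b_s] \le [b]\}$ is closed, and is locally defined by a finitely generated ideal. See \cite[Theorem 3.6]{RR}, \cite[Theorem 7.3]{HV1} and \cite[Theorem I.2.1]{FS}. The Newton stratum $S_b=\{s;\ [b_s]=[b]\}$ is open in $S_{\le b}$.

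\subsection{}\label{poset} We need two properties of $B(G)$.

(1) For $[b] \le [b']$, all maximal chains from $[b]$ to $[b']$ have length
$$\length[b, b']=\<\rho, \nu_{b'}-\nu_b\>+\tfrac12 (\defect(b)-\defect(b')).$$
This is due to Chai, Kottwitz and Hamacher; see \cite[Theorem 3.4]{Vi3}.

(2) Let $[b^-]$ be maximal among the classes smaller than $[b]$. Then there is a $\s$-orbit $o$ of simple roots such that $\<\a_i, \nu_b\>>0$ for $i \in o$ and, with $\omega_o=\sum_{i \in o} \omega_i$, a class $[c] \le [b]$ satisfies $[c] \le [b^-]$ if and only if $\<\omega_o, \nu_c\><\<\omega_o, \nu_b\>$. See \cite[Lemma 5, Remark 6]{Vi2} and \cite[\S 2.1]{Ha2}.

\

The next two statements are the purity theorems of \cite{LV} and \cite{Vi2}, in a form that applies to perfect bases and to any $F$. We include a direct proof. Like Deligne's argument for the $p$-rank (see \cite{LV}), it is based on fixed vectors.

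\begin{prop}\label{unit}
Let $S=\Spec R$ be a variety, $g \in GL_n(\WW(R)[\e\i])$ and $\Phi=g \s$. Assume that at every point of $S$ all slopes of $\Phi$ are nonnegative and the slope $0$ has multiplicity at most one. Then the open set $U$ on which the slope $0$ occurs is affine.
\end{prop}

Affineness descends along integral surjections \cite[Tag 05YU]{SP}. So we may assume that $R$ is a domain, and then replace it by its integral closure in an algebraic closure $\Omega$ of its fraction field. We may also assume that $U \neq \emptyset$.

By the Dieudonn\'e-Manin classification over $\Omega$, there is a $\Phi$-stable lattice, and the $\Phi$-fixed vectors form a line over $F$. The first fact gives $c \ge 0$ such that the matrix of $\e^c \Phi^m$ is integral for all $m \ge 0$. Its entries then lie in $\WW(\Omega) \cap \WW(R)[\e\i]=\WW(R)$. Choose a nonzero fixed vector $v \in \WW(\Omega)^n$, and let $R' \subset \Omega$ be the $R$-algebra generated by the digits of $v$. We show that $\Spec R' \cong U$.

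Let $V$ be an $R$-algebra which is a perfect complete valuation ring of rank one, with maximal ideal $\fm$. The ring $\WW(V)$ is complete and separated for the topology of digitwise convergence. The ideals $(\e^m, [a]^m)$, for a fixed nonzero $a \in \fm$, form a basis of neighborhoods of $0$. If all digits of $u$ lie in $\fm$, then $\s^m(u) \to 0$. Hence

(a) if $u \in \WW(V)^n$ has all its digits in $\fm$, then $\e^c \Phi^m(u) \to 0$.

Next we show that

(b) $\Spec R' \to S$ has image in $U$.

Suppose that a prime $\fp$ of $R'$ contains all digits of $v$. Choose a valuation ring $V_0$ of $\Omega$ dominating $R'_\fp$. It has finite rank, since $\Omega$ has finite transcendence degree over $\kk$. Let $\fq \neq 0$ be the smallest prime of $V_0$ containing all digits of $v$, and let $\fq'$ be the next smaller prime. Let $V$ be the completion of $(V_0/\fq')_\fq$. The image of $v$ in $\WW(V)^n$ is nonzero, fixed by $\Phi$, and has all digits in $\fm$. This contradicts (a). So $v$ has nonzero reduction at every point of $\Spec R'$. The reduction is a fixed vector, which proves (b).

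(c) The digits of $v$ are regular functions on $U$.

Since $R$ is a union of integral extensions which are coordinate rings of normal varieties, it suffices to show that the digits lie in $R_\fp$ for each $\fp \in U$ of height one. This is a valuation ring of rank one. Let $V$ be its completion. Over the residue field there is a nonzero integral fixed vector $\bar u$, because $\fp \in U$. Lift it to $u \in \WW(V)^n$. Then $\e^c(\Phi(u)-u)$ is integral with all digits in $\fm$. By (a), the sequence $\e^{2c} \Phi^m(u)$ converges to some $v' \in \WW(V)^n$. This limit is fixed by $\Phi$ and reduces to $\e^{2c} \bar u \neq 0$. The fixed vectors over the fraction field of $V$ form a line over $F$, so $v \in F v'$. Thus the digits of $v$ lie in $V \cap \Omega=R_\fp$, and (c) is proved.

By (c), $R'_f=R_f$ whenever $\Spec R_f \subset U$. Together with (b), this shows that $\Spec R' \to U$ is an isomorphism. \qed

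\begin{cor}\label{pure}
Let $S$ be a variety and $g \in LG(S)$. Let $[b^-]$ be maximal among the classes smaller than $[b]$. Then $S_{\le b}-S_{\le b^-} \to S_{\le b}$ is an affine morphism.
\end{cor}

We may assume that $S=S_{\le b}$ is affine. Take $o$ as in \ref{poset} (2). Choose a positive multiple $\lambda$ of $\omega_o$ in the root lattice such that $m=\<\lambda, \nu_b\>$ is an integer. The Weyl module $r$ with lowest weight $-\lambda$ is defined over $F$. The weight $-\lambda$ has multiplicity one, and every other weight is $-\lambda+\sum n_i \a_i$ with all $n_i \ge 0$ and $n_i>0$ for some $i \in o$.

Set $\Phi=\e^m r(g) \s$. Its slopes at $s$ are $m+\<\chi, \nu_{b_s}\>$, where $\chi$ runs over the weights of $r$. The smallest is $\<\lambda, \nu_b-\nu_{b_s}\> \ge 0$, and it is zero exactly when $s \notin S_{\le b^-}$. In that case $\nu_b-\nu_{b_s}$ is a nonnegative combination of simple coroots outside $o$. So $\<\a_i, \nu_{b_s}\> \ge \<\a_i, \nu_b\>>0$ for $i \in o$, and the slope $0$ has multiplicity one. Now apply Proposition \ref{unit}. \qed

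\begin{thm}\label{newton}
Let $S$ be a variety and $g \in LG(S)$. Assume that $S=S_{\le b'}$. Then for all $[b] \le [b']$,
$$\depth_\ca S_{\le b} \ge \depth_\ca S-\length[b, b'].$$
\end{thm}

Choose a maximal chain from $[b]$ to $[b']$, and apply Corollary \ref{pure} and Lemma \ref{aff} to each step. \qed

\begin{rmk*}
The statement is \'etale local on $S$. So it applies to any local $G$-shtuka over $S$.
\end{rmk*}

\section{ADLV and Newton strata}

\subsection{}\label{setup} We now view $I$ and $K$ as subgroup schemes of $LG$. Let $Y \subset LG$ be a locally closed finite union of $I$-double cosets, and set
$$X_Y(b)=\{gI;\ g\i b \s(g) \in Y\}.$$
This is a variety by \cite{HaV}.

For $n \ge 1$, let $I_n$ be the kernel of $K \to G(\fo/\e^n)$, and set $r_n=\dim I/I_n$ and $Y_n=Y/I_n$. Then $Y_n \to Y/I$ is smooth of relative dimension $r_n$, and $Y=\varprojlim Y_n$ is a limit as in Lemma \ref{lim}. The map $Y \to Y_n$ has sections over affine open sets, because $I_n$ is a limit of successive extensions of additive groups.

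The Newton strata of $Y$ are finite in number and constructible. So for $n \gg 0$ they are the preimages of subsets of $Y_n$, which are the Newton strata of any local section. Let $N=Y_b$ be the stratum of $[b]$, and let $N_n$ be its image in $Y_n$ for $n \gg 0$. By \ref{dep} (3), $\depth_\ca N_n-r_n$ does not depend on $n$.

\subsection{}\label{facts} Let $\tilde X \subset LG$ be the preimage of $X_Y(b)$. We have two maps
$$X_Y(b) \longleftarrow \tilde X \stackrel{\pi}{\longrightarrow} N, \qquad \pi(g)=g\i b \s(g).$$
The first is an $I$-torsor. We will use the following results.

(1) The map $\pi$ is a torsor under the locally profinite group $J_b(F)$ for the pro-\'etale topology. This is \cite[Theorem I.2.1]{FS}, which identifies the stack of $G$-isocrystals of constant class $[b]$ on perfect schemes with the classifying stack of $J_b(F)$. Hence $\pi$ is weakly \'etale. By Olivier's theorem \cite[Tag 092Z]{SP}, it induces isomorphisms on strict henselizations.

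(2) The class $[b]$ contains $\dot z$ for some $\s$-straight $z \in \tW$, that is, one with $l(z)=\<2\rho, \nu_b\>$. For every $\s$-straight $z$, the group $I$ acts transitively on $I \dot z I$ by $\s$-conjugation. See \cite[Theorem 3.7, Proposition 4.5]{He2}, and \cite[Section 2]{He3} for general $F$.

\begin{prop}\label{transfer}
For $n \gg 0$, we have
\begin{align*}
\depth_\ca X_Y(b) &\ge \depth_\ca N_n-r_n-\<2\rho, \nu_b\>, \\
\dim X_Y(b) &\le \dim N_n-r_n-\<2\rho, \nu_b\>.
\end{align*}
\end{prop}

Write $X=X_Y(b)$. For $x \in X$, let $\tilde x$ be the generic point of the fiber of $\tilde X$ over $x$. Let $y=\pi(\tilde x)$, and let $y_n$ be its image in $N_n$.

(a) For $n \gg 0$, $y$ is the generic point of the fiber of $N$ over $y_n$.

By \ref{facts} (1) and Lemma \ref{lim}, $\dim \co_{N, y}=\dim \co_{\tilde X, \tilde x}=\dim \co_{X, x}$ is finite. By flatness, this number bounds $\dim \co_{N_n, y_n}$ for all $n$. In passing from $n$ to $n+1$, the latter dimension increases by the codimension of $y_{n+1}$ in its fiber. So this codimension is eventually zero, and (a) follows.

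Applying Lemma \ref{lim} on both sides of $\pi$, we obtain:

(b) For $n \gg 0$, $H^i_x(X, \ca) \neq 0$ if and only if $H^i_{y_n}(N_n, \ca) \neq 0$.

By (a), the integer $\delta(x)=d(y_n)-r_n-d(x)$ is independent of $n \gg 0$. It does not depend on $Y$ either. Every point of $LG/I$ lies in some $X_Y(b)$, so $\delta$ is a function on $LG/I$.

(c) If $x$ is a specialization of $x'$, then $\delta(x)=\delta(x')$.

Choose $Y$ so that $X$ contains both points, and define $y'$ and $y'_n$ from $x'$. Let $Z$ be the closure of $y'$ in $N$. It contains $y$ and is stable under $\s$-conjugation by $I$. By (a), for $n \gg 0$ it is the preimage of the closure $Z_n$ of $y'_n$.

The set $\pi\i(Z)$ is closed and $I$-stable, so it is the preimage of a closed subset $Z' \subset X$. Since $\pi$ is flat, every generic point of $\pi\i(Z)$ lies over $y'$. Since $\pi$ is a torsor, it is then a $J_b(F)$-translate of $\tilde x'$. So $Z'$ has pure dimension $d(x')$. Using Lemma \ref{lim} and \ref{facts} (1) once more,
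\begin{align*}
d(x')-d(x) &=\dim \co_{Z', x}=\dim \co_{\pi\i(Z), \tilde x}=\dim \co_{Z, y} \\
&=\dim \co_{Z_n, y_n}=d(y'_n)-d(y_n).
\end{align*}
This proves (c).

(d) $\delta(x)=\<2\rho, \nu_b\>$ for all $x$.

By (c), $\delta$ is constant on each connected component of $LG/I$. By \ref{facts} (2), we may assume that $b=\dot z$ with $z$ $\s$-straight. Each component contains a point $x=\dot \tau I$ with $l(\tau)=0$. The element $z'=\tau\i z \s(\tau)$ is $\s$-straight of the same length as $z$. So $\pi$ maps the fiber $\dot \tau I$ onto the $\kk$-points of $I \dot z' I$, and $y$ is the generic point of this double coset. Thus $d(y_n)=r_n+l(z)$ and $d(x)=0$, which proves (d).

By (d), $d(x)=d(y_n)-r_n-\<2\rho, \nu_b\>$ for every $x \in X$ and $n \gg 0$. This gives the second inequality, and together with (b) it gives the first. \qed

\begin{cor}\label{bound}
Assume that every class meeting $Y$ is at most $[b']$. Then for all $[b] \le [b']$,
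$$\depth_\ca X_Y(b) \ge \depth_\ca (Y/I)-\length[b, b']-\<2\rho, \nu_b\>.$$
\end{cor}

Apply Theorem \ref{newton} to local sections of $Y \to Y_n$. Since $N_n$ is open in $(Y_n)_{\le b}$, we get $\depth_\ca N_n \ge \depth_\ca(Y/I)+r_n-\length[b, b']$. Now use Proposition \ref{transfer}. \qed

\section{Main result}

\begin{thm}\label{main1}
Let $\mu$ be a dominant coweight and $b \in G(L)$.

(1) If $X_\mu(b) \neq \emptyset$, then it is a cohomological complete intersection.

(2) If $F$ has characteristic $p$, then $X_{\le \mu}(b)$ is Cohen-Macaulay.
\end{thm}

If either variety is nonempty, then $[b] \le [\e^\mu]$ by Mazur's inequality. By \cite{GHKR}, \cite{Vi1}, \cite{Ha1} and \cite{Zh}, both then have dimension
$$d=\<\rho, \mu-\nu_b\>-\tfrac12 \defect(b).$$

Take $Y=K \e^\mu K$ and $b'=\e^\mu$. Then $Y/I$ is smooth of dimension $\<2\rho, \mu\>+l(w_0)$. The map $X_Y(b) \to X_\mu(b)$ is a base change of $LG/I \to LG/K$, so it is smooth and surjective of relative dimension $l(w_0)$. We have $\defect(b')=0$ and $\<\rho, \nu_{b'}\>=\<\rho, \mu\>$. By Corollary \ref{bound}, \ref{dep} (3) and \ref{poset} (1),
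$$\depth X_\mu(b) \ge \<2\rho, \mu\>-\<\rho, \mu-\nu_b\>-\tfrac12 \defect(b)-\<2\rho, \nu_b\>=d.$$
This proves (1).

For (2), take for $Y$ the closure of $K \e^\mu K$. In equal characteristic the Schubert variety $Y/K$ is the perfection of a Cohen-Macaulay variety \cite{FHLR}. So $\depth_\co (Y/K)=\<2\rho, \mu\>$, and the same computation gives $\depth_\co X_{\le \mu}(b) \ge d$. \qed

\begin{rmk*}
In mixed characteristic, the proof gives (2) whenever the Schubert variety attached to $\mu$ is Cohen-Macaulay. We do not address that question here. If $\mu$ is minuscule, as for Rapoport-Zink spaces, then $X_{\le \mu}(b)=X_\mu(b)$ and (1) applies.
\end{rmk*}

\subsection{} Let $w \in \tW$. Let $[b_w]$ be the generic class of $I \dot w I$, which is the largest class meeting it. Let $\eta(w)$ be the element of the finite Weyl group attached to $w$ in \cite{He2}. The virtual dimension is
$$d_w(b)=\tfrac12 \bigl(l(w)+l(\eta(w))-\defect(b)\bigr)-\<\rho, \nu_b\>.$$
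By \cite[Theorem 2.30]{He3}, $\dim X_w(b) \le d_w(b)$. Set
$$c(w)=\tfrac12 \bigl(l(\eta(w))-l(w)+\<2\rho, \nu_{b_w}\>-\defect(b_w)\bigr).$$
Following \cite{MV}, $w$ is {\it cordial} if $c(w)=0$. For example, every element of the antidominant Weyl chamber is cordial \cite[Theorem 1.2]{MV}.

\begin{thm}\label{main2}
Assume that $X_w(b) \neq \emptyset$. Then
$$d_w(b)-c(w) \le \depth X_w(b) \le \dim X_w(b) \le d_w(b),$$
and $c(w) \le \frac12 l(w_0)$. In particular, if $w$ is cordial, then $X_w(b)$ is a cohomological complete intersection.
\end{thm}

Take $Y=I \dot w I$ and $b'=b_w$. Then $Y/I$ is smooth of dimension $l(w)$. By Corollary \ref{bound} and \ref{poset} (1),
$$\depth X_w(b) \ge l(w)-\length[b, b_w]-\<2\rho, \nu_b\>=d_w(b)-c(w).$$
The second inequality of Proposition \ref{transfer}, applied to $b_w$, gives $\<2\rho, \nu_{b_w}\> \le l(w)$. Hence $c(w) \le \frac12 l(\eta(w)) \le \frac12 l(w_0)$. \qed

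\begin{cor}\label{shimura}
Let $S$ be the perfection of the geometric special fiber of the canonical integral model of a Shimura variety of Hodge type, with hyperspecial level at $p>2$ and small level away from $p$. Alternatively, let $S$ be the perfection of a Siegel modular variety over $\kk$ with small level prime to $p$, for any $p$. Then every nonempty $S_{\le b}$ is a cohomological complete intersection.
\end{cor}

The variety $S$ is smooth of dimension $\<2\rho, \mu\>$, where $\mu$ is the coweight of the Shimura datum. It carries a local $G$-shtuka bounded by $\mu$, which defines the Newton stratification \cite[\S 7.2]{XZ}. By \cite{Ha2}, or \cite{Oo} in the Siegel case, $S_{\le b}$ has codimension $\length[b, \e^\mu]$. Now apply Theorem \ref{newton}. \qed

\begin{cor}\label{conn}
Let $X$ be one of the varieties in Theorem \ref{main1} or Corollary \ref{shimura}, or let $X=X_w(b)$ with $w$ cordial. Set $d=\dim X$.

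(1) Let $X=X_1 \cup X_2$, where $X_1$ and $X_2$ are unions of irreducible components and have no component in common. Then $X_1 \cap X_2$ is empty or of pure dimension $d-1$. In particular, each connected component of $X$ is connected in codimension one.

(2) If $X$ is the supersingular locus of a Siegel modular variety and $D \subset X$ is an ample divisor, then $H^i(X, \FF_\ell) \to H^i(D, \FF_\ell)$ is bijective for $i<d-1$ and injective for $i=d-1$.
\end{cor}

Part (1) is Hartshorne's argument \cite{Hs1}. Let $x$ be a generic point of $X_1 \cap X_2$. The punctured spectrum of $\co_{X, x}$ is disconnected, so it carries an idempotent which does not extend. Thus $H^1_x(X, \co) \neq 0$ and $d(x) \ge d-1$.

In (2), $X$ is projective, $X-D$ is affine and $\FF_\ell[d]$ is perverse. By Artin vanishing \cite[4.1.2]{BBD}, $H^i_c(X-D, \FF_\ell)=0$ for $i<d$. \qed

\section{Further discussions}

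\subsection{}\label{mac} The passage to the perfection cannot be omitted. Let $G=GL_4$ and $\mu=(1, 1, 0, 0)$. For a $2 \times 2$ matrix $A$, set
$$g(A)=\begin{pmatrix} [A] & \e \\ 1 & 0 \end{pmatrix},$$
where $[A]$ is the entrywise Teichm\"uller lift. The map $A \mapsto g(A)K$ is an open chart of the Grassmannian $K \e^\mu K/K$. For $F=\mathbb Q_p$, this family describes the universal deformation of a superspecial $p$-divisible group of height $4$, with Hasse-Witt matrix $A$.

The closed Newton stratum of $\nu=(1, \frac13, \frac13, \frac13)$ is the locus where the slope $0$ does not occur. It is the set of $A$ with $A \s(A)=0$, that is, the set of matrices
$$\begin{pmatrix} -s t^q & s^{q+1} \\ -t^{q+1} & s^q t \end{pmatrix}.$$
As a reduced subscheme of the ordinary affine space $\AA^4$, its coordinate ring is $\kk[s^{q+1}, s^q t, s t^q, t^{q+1}]$. For $q \ge 3$ this ring is not normal, although it is regular away from the vertex. So it is not Cohen-Macaulay. For $q=3$ it is Macaulay's classical example.

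The next larger closed stratum is the quadric cone $\det A=0$. Our stratum is the cone over a curve of bidegree $(1, q)$ on the quadric, so no multiple of it is a Cartier divisor there. This is why Lemma \ref{aff} is needed in place of an argument with regular sequences.

By \cite{Hs2}, this stratum is still a set-theoretic complete intersection. We do not know whether all the strata in Corollary \ref{shimura} are locally set-theoretic complete intersections.

\subsection{} In the fully Hodge-Newton decomposable cases, the basic locus is a union of classical Deligne-Lusztig varieties \cite{GHN2}. We now show that in general the intersections of its components admit no classification of this kind.

Let $F'/F$ be the unramified quadratic extension and $G=\mathrm{Res}_{F'/F} GL_n$ with $n \ge 3$. Let $\mu=(\mu_1, \mu_2)$, where $\mu_1=(1, \dots, 1, 0, 0)$ and $\mu_2=(0, 0, -1, \dots, -1)$. Set $\tau=\s^2$. The map $(g_1 K, g_2 K) \mapsto (g_1 \fo^n, \s(g_2) \fo^n)$ identifies $X_\mu(1)$ with the variety of pairs of lattices in $L^n$
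$$X^{(n)}=\{(\Lambda, \Lambda');\ \e(\Lambda+\tau \Lambda) \subset \Lambda' \subset \Lambda \cap \tau \Lambda,\ \dim \Lambda'/\e \Lambda=2\}.$$
It has dimension $2(n-2)$. For $F=\mathbb Q_p$, it describes the basic locus of a unitary Shimura variety of the type considered in \cite{HTX}.

Let $\Lambda_0=\fo^n$ and $V=\Lambda_0/\e \Lambda_0$. The locus $C_0=\{\Lambda=\Lambda_0\}$ is the Grassmannian $\Gr_2(V)$ of planes $U=\Lambda'/\e \Lambda_0$. It has dimension $2(n-2)$, so it is an irreducible component of $X^{(n)}$.

\begin{lem}\label{div}
Let $E \subset V$ be a $\tau$-stable subspace of codimension $2$. Then there is an irreducible component $C_E$ of $X^{(n)}$ with $C_E \cap C_0=\{U;\ U \cap E \neq 0\}$.
\end{lem}

Let $M \subset \Lambda_0$ be the preimage of $E$, and set $V'=\e\i M/M$. For a subspace $A \subset V'$, let $\Lambda_A$ be its preimage in $\e\i M$. The plane $A_0=\Lambda_0/M$ is $\tau$-stable.

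Set $D=\{A \in \Gr_2(V');\ \dim A \cap \tau A=1\}$. This is a Deligne-Lusztig variety of pure dimension $n-1$. Let $\bar D$ be the closure of $\{(A \cap \tau A, A, A+\tau A);\ A \in D\}$ in the variety of flags $A_1 \subset A_2 \subset A_3$ with $\dim A_i=i$.

Over $\bar D$, consider the $\PP^{n-3}$-bundle of lattices $\Lambda'$ with
$$\e \Lambda_{A_3} \subset \Lambda' \subset \Lambda_{A_1}, \qquad \dim \Lambda'/\e \Lambda_{A_3}=1.$$
It maps properly to $X^{(n)}$ by $(\Lambda_{A_2}, \Lambda')$, and the map is injective over $D$. So its image $C$ is closed of pure dimension $(n-1)+(n-3)=2(n-2)$. Thus $C$ is a union of irreducible components of $X^{(n)}$.

We claim that $\bar D$ contains every flag with $A_2=A_0$. Choose a $\tau$-stable complement $A'$ of $A_0$. The graphs of the maps $\phi: A_0 \to A'$ form an open neighborhood of $A_0$ in $\Gr_2(V')$. The graph $A$ of $\phi$ lies in $D$ if and only if $\psi=\phi-\tau(\phi)$ has rank one. In that case $A \cap \tau A$ is the graph of $\phi|_{\ker \psi}$, and $A+\tau A=A+\mathrm{im}\, \psi$. The Lang map $\phi \mapsto \phi-\tau(\phi)$ is \'etale. So for any $\psi$ of rank one, the preimage of the line $\kk \psi$ is a curve through $0$. Along this curve the flag tends to $(\ker \psi, A_0, A_0+\mathrm{im}\, \psi)$, which proves the claim.

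The flags with $A_2=A_0$ correspond to pairs consisting of a line $\e \Lambda_{A_3}/\e \Lambda_0$ in $E$ and a hyperplane $\Lambda_{A_1}/\e \Lambda_0$ containing $E$. Therefore $C \cap C_0$ is the set of planes which contain a line of $E$ and lie in a hyperplane containing $E$. This is the Schubert divisor $\{U;\ U \cap E \neq 0\}$. It is irreducible, so we may take for $C_E$ a component of $C$ containing it. \qed

\begin{thm}\label{univ}
Let $Z$ be a nonempty projective scheme over $\FF_q$. Then for some $n$, the perfection of $Z_\kk$ is isomorphic to an intersection of finitely many irreducible components of $X^{(n)}$.
\end{thm}

We use Reineke's realization of $Z$ as a quiver Grassmannian \cite{Re}. Let $Z \subset \PP^m$, $m \ge 1$, be defined over $\FF_q$ by forms of a common degree $a \ge 2$. Let $P_a$ be the space of forms of degree $a$ in $x_0, \dots, x_m$. Let $V_1 \subset P_a^*$ be the annihilator of the equations of $Z$, and set $V_2=P_{a-1}^*$. Define $\phi_i: V_1 \to V_2$ by $(\phi_i u)(f)=u(x_i f)$.

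Suppose that $0 \neq u \in V_1$ and that $\phi_i u=z_i u'$ for all $i$, with $u' \neq 0$ and $z_i \in \kk$. Then $z \neq 0$ and $u$ kills $(z_i x_j-z_j x_i) P_{a-1}$. So $u$ is a multiple of evaluation at $z$, and $z$ defines a point of $Z$. Hence the Veronese embeddings identify $Z$, up to nilpotents, with the variety of pairs of lines $U_1 \subset V_1$, $U_2 \subset V_2$ such that $\phi_i(U_1) \subset U_2$ for all $i$.

Identify $V$ with $V_1 \oplus V_2$ over $\FF_q$. The map $(U_1, U_2) \mapsto U_1 \oplus U_2$ identifies this variety with the set of planes in $V$ that have nonzero intersection with $V_1$, with $V_2$, and with the graph of each $\phi_i$.

Let $E'$ be one of these subspaces. A plane $U$ meets $E'$ nontrivially if and only if all $2 \times 2$ minors of $U \to V/E'$ vanish in a basis of $V/E'$ defined over $\FF_q$. Each minor gives the condition $U \cap E \neq 0$ for a $\tau$-stable subspace $E$ of codimension $2$. By Lemma \ref{div}, the perfection of $Z_\kk$ is the intersection of $C_0$ with finitely many components $C_E$. \qed

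\begin{thebibliography}{BBLSZ}

\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein and P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).

\bibitem[BBLSZ]{BBLSZ} B. Bhatt, M. Blickle, G. Lyubeznik, A. K. Singh and W. Zhang, \emph{Applications of perverse sheaves in commutative algebra}, arXiv:2308.03155.

\bibitem[BS]{BS} B. Bhatt and P. Scholze, \emph{Projectivity of the Witt vector affine Grassmannian}, Invent. Math. 209 (2017).

\bibitem[CL]{CL} R. Cass and J. Louren\c co, \emph{Mod $p$ sheaves on Witt flags}, arXiv:2503.01796.

\bibitem[dJO]{dJO} A. J. de Jong and F. Oort, \emph{Purity of the stratification by Newton polygons}, J. Amer. Math. Soc. 13 (2000).

\bibitem[FHLR]{FHLR} N. Fakhruddin, T. Haines, J. Louren\c co and T. Richarz, \emph{Singularities of local models}, Math. Ann. 391 (2025).

\bibitem[FI]{FI} M. Fox and N. Imai, \emph{The supersingular locus of the Shimura variety of $\mathrm{GU}(2,n-2)$}, arXiv:2108.03584.

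\bibitem[FS]{FS} L. Fargues and P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.

\bibitem[GH]{GH} U. G\"ortz and X. He, \emph{Dimension of affine Deligne-Lusztig varieties in affine flag varieties}, Doc. Math. 15 (2010).

\bibitem[GHKR]{GHKR} U. G\"ortz, T. Haines, R. Kottwitz and D. Reuman, \emph{Dimensions of some affine Deligne-Lusztig varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. 39 (2006).

\bibitem[GHN1]{GHN1} U. G\"ortz, X. He and S. Nie, \emph{$P$-alcoves and nonemptiness of affine Deligne-Lusztig varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).

\bibitem[GHN2]{GHN2} U. G\"ortz, X. He and S. Nie, \emph{Fully Hodge-Newton decomposable Shimura varieties}, Peking Math. J. 2 (2019).

\bibitem[Ha1]{Ha1} P. Hamacher, \emph{The dimension of affine Deligne-Lusztig varieties in the affine Grassmannian}, Int. Math. Res. Not. (2015).

\bibitem[Ha2]{Ha2} P. Hamacher, \emph{The almost product structure of Newton strata in the deformation space of a Barsotti-Tate group with crystalline Tate tensors}, Math. Z. 287 (2017).

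\bibitem[HaV]{HaV} P. Hamacher and E. Viehmann, \emph{Finiteness properties of affine Deligne-Lusztig varieties}, Doc. Math. 25 (2020).

\bibitem[He1]{He1} X. He, \emph{Closure of Steinberg fibers and affine Deligne-Lusztig varieties}, Int. Math. Res. Not. (2011).

\bibitem[He2]{He2} X. He, \emph{Geometric and homological properties of affine Deligne-Lusztig varieties}, Ann. of Math. 179 (2014).

\bibitem[He3]{He3} X. He, \emph{Hecke algebras and $p$-adic groups}, Current Developments in Mathematics 2015, Int. Press, 2016.

\bibitem[Hs1]{Hs1} R. Hartshorne, \emph{Complete intersections and connectedness}, Amer. J. Math. 84 (1962).

\bibitem[Hs2]{Hs2} R. Hartshorne, \emph{Complete intersections in characteristic $p>0$}, Amer. J. Math. 101 (1979).

\bibitem[HTX]{HTX} D. Helm, Y. Tian and L. Xiao, \emph{Tate cycles on some unitary Shimura varieties mod $p$}, Algebra Number Theory 11 (2017).

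\bibitem[HV1]{HV1} U. Hartl and E. Viehmann, \emph{The Newton stratification on deformations of local $G$-shtukas}, J. Reine Angew. Math. 656 (2011).

\bibitem[HV2]{HV2} U. Hartl and E. Viehmann, \emph{Foliations in deformation spaces of local $G$-shtukas}, Adv. Math. 229 (2012).

\bibitem[LV]{LV} J. Li and A. Vasiu, \emph{Purity of crystalline strata}, Tunis. J. Math. 1 (2019).

\bibitem[Ly]{Ly} G. Lyubeznik, \emph{On the vanishing of local cohomology in characteristic $p>0$}, Compos. Math. 142 (2006).

\bibitem[MV]{MV} E. Mili\'cevi\'c and E. Viehmann, \emph{Generic Newton points and the Newton poset in Iwahori-double cosets}, Forum Math. Sigma 8 (2020).

\bibitem[Ni]{Ni} S. Nie, \emph{Irreducible components of affine Deligne-Lusztig varieties}, Camb. J. Math. 10 (2022).

\bibitem[Oo]{Oo} F. Oort, \emph{Newton polygon strata in the moduli space of abelian varieties}, in Moduli of abelian varieties, Progr. Math. 195, 2001.

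\bibitem[Re]{Re} M. Reineke, \emph{Every projective variety is a quiver Grassmannian}, Algebr. Represent. Theory 16 (2013).

\bibitem[RR]{RR} M. Rapoport and M. Richartz, \emph{On the classification and specialization of $F$-isocrystals with additional structure}, Compos. Math. 103 (1996).

\bibitem[RV]{RV} M. Roth and R. Vakil, \emph{The affine stratification number and the moduli space of curves}, CRM Proc. Lecture Notes 38, 2004.

\bibitem[SP]{SP} The Stacks Project Authors, \emph{The Stacks Project}.

\bibitem[St]{St} R. Steinberg, \emph{Regular elements of semisimple algebraic groups}, Publ. Math. IH\'ES 25 (1965).

\bibitem[Ta]{Ta} Y. Takaya, \emph{Equidimensionality of affine Deligne-Lusztig varieties in mixed characteristic}, arXiv:2212.13499.

\bibitem[Va]{Va} A. Vasiu, \emph{Crystalline boundedness principle}, Ann. Sci. \'Ec. Norm. Sup\'er. 39 (2006).

\bibitem[Vi1]{Vi1} E. Viehmann, \emph{The dimension of some affine Deligne-Lusztig varieties}, Ann. Sci. \'Ec. Norm. Sup\'er. 39 (2006).

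\bibitem[Vi2]{Vi2} E. Viehmann, \emph{Newton strata in the loop group of a reductive group}, Amer. J. Math. 135 (2013).

\bibitem[Vi3]{Vi3} E. Viehmann, \emph{On the geometry of the Newton stratification}, arXiv:1511.03156.

\bibitem[Vo]{Vo} I. Vollaard, \emph{The supersingular locus of the Shimura variety for $\mathrm{GU}(1,s)$}, Canad. J. Math. 62 (2010).

\bibitem[XZ]{XZ} L. Xiao and X. Zhu, \emph{Cycles on Shimura varieties via geometric Satake}, arXiv:1707.05700.

\bibitem[Zh]{Zh} X. Zhu, \emph{Affine Grassmannians and the geometric Satake in mixed characteristic}, Ann. of Math. 185 (2017).

\bibitem[ZZ]{ZZ} R. Zhou and Y. Zhu, \emph{Twisted orbital integrals and irreducible components of affine Deligne-Lusztig varieties}, Camb. J. Math. 8 (2020).

\end{thebibliography}

\end{document}
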